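\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\tN}{\tilde{N}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Mass-critical NLS in every symmetry class]{The sharp scattering threshold for the mass-critical nonlinear Schr\"odinger equation in every symmetry class}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{scattering, mass-critical nonlinear Schr\"odinger equation, symmetry, multi-solitons}

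\begin{abstract}
We study the focusing mass-critical nonlinear Schr\"odinger equation for $L^2$ data fixed by a closed subgroup of $U(1)\times O(d)$. For every such group and every $d\geq1$, we determine the least mass of a solution that does not scatter. For odd data on the line it is twice the ground state mass, and in the plane it can be arbitrarily large. At the threshold, every non-scattering solution approaches one orbit of solitons along a sequence of times.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
This paper concerns the focusing mass-critical nonlinear Schr\"odinger equation
\begin{equation}\tag{NLS}\label{NLS}
\begin{cases}
i\partial_t u+\Delta u+F(u)=0, & F(u):=|u|^{4/d}u,\\
u(0)=u_0\in L^2(\R^d),
\end{cases}
\end{equation}
in dimension $d\geq1$. Put $q:=2+4/d$ and $S_I(u):=\int_I\int_{\R^d}|u|^q\,dx\,dt$. Each $u_0$ generates a solution on a maximal interval $(T_-,T_+)$. The norm $S_{[0,T_+)}(u)$ is finite exactly when $u$ \emph{scatters forward}, that is, $T_+=\infty$ and $e^{-it\Delta}u(t)$ converges in $L^2$ as $t\to\infty$ (see \cite{Caz,KV}). The flow preserves the first of the following quantities, and all three for $H^1$ data:
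\begin{align}
\tag{Mass} M(u)&:=\|u\|_{L^2}^2,\\
\tag{Energy} E(u)&:=\frac12\|\nabla u\|_{L^2}^2-\frac1q\|u\|_{L^q}^q,\\
\tag{Momentum} P(u)&:=\im\int_{\R^d}\overline{u}\,\nabla u\,dx.
\end{align}

Every nonzero $H^1$ solution of
\begin{equation}\label{ell}
-\Delta\psi+\psi=F(\psi)
\end{equation}
gives a standing wave $e^{it}\psi$, which does not scatter. Let $Q$ be the positive radial solution of \eqref{ell}. Weinstein \cite{W} showed that $E(f)>0$ when $0<M(f)<M(Q)$, so that $H^1$ solutions below this mass are global. Scattering was obtained for radial data in dimensions $d\geq2$ by Killip, Tao, and Visan \cite{KTV} and Killip, Visan, and Zhang \cite{KVZ}, and for all data by Dodson.

\begin{theorem}[\cite{D15}]\label{thmD}
If $M(u_0)<M(Q)$, then the solution is global and scatters in both time directions.
\end{theorem}

The non-scattering solutions of mass $M(Q)$ were studied by Merle \cite{M93} and Dodson \cite{D23,D24}. Fan \cite{Fan} and Dodson \cite{D21} proved weak sequential convergence to $Q$ for mass slightly above $M(Q)$.

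The function $Q$ has constant phase, so it does not belong to symmetry classes such as odd functions, vortices, or the necklace beams of nonlinear optics. One expects a higher threshold in these classes. For planar vortices, Fibich and Gavish \cite{FG} identified the mass below which $H^1$ solutions are global, and Simpson and Zwiers \cite{SZ} studied collapse above it. For mass-supercritical and energy-subcritical powers, Inui \cite{I1,I2} proved scattering above the ground state for $H^1$ solutions with group invariance. Those results rest on an $H^1$ bound that fixes the scale of the solution, and no such bound exists for \eqref{NLS} in $L^2$. To our knowledge, the scattering threshold of \eqref{NLS} has not been determined even for odd functions on the line. We determine it for every symmetry group.

\subsection{Main Result}
An element $\sigma=(c,A)$ of $U(1)\times O(d)$ acts on points by $\sigma x:=Ax$ and on functions by $(\sigma f)(x):=cf(A^{-1}x)$. Let $G$ be a closed subgroup, and let $L^2_G$ and $H^1_G$ be the spaces of functions fixed by $G$. We always assume $L^2_G\neq\{0\}$. The flow preserves $L^2_G$. We define
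\[
M_G:=\inf\{M(f): f\in H^1_G\setminus\{0\},\ E(f)\leq0\}.
\]
We write $Gx$ for the orbit and $G_x$ for the stabilizer of $x\in\R^d$. A pair $(x,\psi)$ is called a \emph{$G$-cluster} if $Gx$ is finite and $\psi\in H^1_{G_x}\setminus\{0\}$ solves \eqref{ell}. Its \emph{mass} is $\#(Gx)\,M(\psi)$. The choice $x=0$ gives the $G$-invariant standing waves.

Let $\Gamma$ be the group of the unitary operators
\[
g_{\theta,\lambda,x_0,\xi}f(y):=e^{i\theta}e^{i\xi\cdot y}\lambda^{-d/2}f\Big(\frac{y-x_0}{\lambda}\Big).
\]
We say that a sequence $g_n=g_{\theta_n,\lambda_n,x_n,\xi_n}$ is \emph{adapted to $x$} if $G_x$ fixes $x_n$ and $\xi_n$, and
\begin{equation}\label{sep}
\lambda_n^{-1}|\sigma x_n-x_n|+\lambda_n|\sigma\xi_n-\xi_n|\to\infty\quad\text{for all }\sigma\in G\setminus G_x .
\end{equation}
Then $g_n$ commutes with $G_x$. Hence, for $\psi\in L^2_{G_x}$, the function $\sigma g_n\psi$ depends only on the coset $\sigma G_x$.

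\begin{theorem}\label{main}
Let $d\geq1$ and let $G$ be as above.
\begin{enumerate}
\item For each $m<M_G$ there is $C(m,G)<\infty$ such that every solution with $u_0\in L^2_G$ and $M(u_0)\leq m$ is global and satisfies $S_\R(u)\leq C(m,G)$. In particular, it scatters in both time directions.
\item The least mass of a $G$-cluster exists and equals $M_G$. There is a $G$-invariant solution of mass exactly $M_G$ that exists for all large times and does not scatter. There is also one that blows up in finite time.
\item Suppose that $u_0\in L^2_G$, $M(u_0)=M_G$, and $u$ does not scatter forward. Then there are a $G$-cluster $(x,\psi)$ of mass $M_G$, times $t_n\to T_+$, and a sequence $g_n\in\Gamma$ adapted to $x$ such that
\[
\Big\|u(t_n)-\sum_{\sigma\in G/G_x}\sigma g_n\psi\Big\|_{L^2}\to0 .
\]
\end{enumerate}
\end{theorem}

For the trivial group, (1) is Theorem \ref{thmD}. We have $M_G>M(Q)$ as soon as $G$ contains an element $(c,A)$ with $c\neq1$. For functions that are odd with respect to a finite reflection group $W$, we have $M_G=\#W\cdot M(Q)$, and the sum in (3) consists of $\#W$ copies of $Q$ with alternating signs. These facts are proved in Appendix \ref{appB}, where we also compute $M_G$ for every $G\subset\{\pm1\}\times O(2)$.

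\begin{remark}\
\begin{enumerate}
\item The group may be finite or infinite. We do not assume that $H^1_G$ embeds compactly in $L^q$, that the infimum $M_G$ is attained, or that the standing waves are unique or nondegenerate.
\item The convergence in (3) is proved only along a sequence of times. We do not classify the solutions of mass $M_G$.
\end{enumerate}
\end{remark}

\subsection{Idea of proof}
The Morawetz estimate in \cite{D15} obtains its sign from Weinstein's inequality, applied to cutoffs of the solution with arbitrary centers. Such cutoffs are not symmetric, and here their mass may exceed $M(Q)$. We therefore treat the dynamics and the symmetry separately.

For the dynamics, we take solutions of bounded mass and unbounded Strichartz norm, and form the set of all their weak limits modulo $\Gamma$. The minimization argument of Kenig and Merle \cite{KM}, carried out inside this set, produces an almost periodic solution. This use of weak limits is due to Duyckaerts, Kenig, and Merle \cite{DKM}, and Fan \cite{Fan} applied it to \eqref{NLS} near the mass $M(Q)$. We then show that the set contains a nonzero $H^1$ function of nonpositive energy. If it did not, compactness alone would give the Morawetz estimate its sign, whatever the mass. For $H^1$ blow-up solutions, limiting profiles of this kind were found by Nawa \cite{N}.

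For the symmetry, we show that a weak limit of $G$-invariant functions is invariant under some stabilizer $G_x$ and occurs $\#(Gx)$ times. This counting is due to Inui \cite{I1} for finite groups and spatial translations. We need it for compact groups acting on phase space. It shows that the copies of the limit carry mass at least $M_G$.

Section \ref{sec2} treats the variational problem and constructs non-scattering solutions. Section \ref{sec3} states the known results that we use. Theorem \ref{main} (1) is proved in Section \ref{sec4}, and (2) and (3) in Section \ref{sec5}. Appendix \ref{appA} contains two auxiliary lemmas, and Appendix \ref{appB} contains examples.

\section{Variational Argument and Non-Scattering Solutions}\label{sec2}

Radial mollifiers and cutoffs preserve $L^2_G$, so $H^1_G\neq\{0\}$. Every $f\in H^1_G\setminus\{0\}$ has a nonzero multiple of zero energy. Hence $M(Q)\leq M_G<\infty$ and
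\begin{equation}\label{GN}
\|f\|_{L^q}^q\leq\frac q2\Big(\frac{M(f)}{M_G}\Big)^{2/d}\|\nabla f\|_{L^2}^2,\qquad f\in H^1_G .
\end{equation}

\begin{lemma}\label{var}\
\begin{enumerate}
\item $M_G$ is the infimum of $M(f)$ over compactly supported $f\in H^1_G$ with $E(f)<0$.
\item If $Gx$ is finite, then $M_G\leq\#(Gx)\,M_{G_x}$. In particular, every $G$-cluster has mass at least $M_G$.
\item If $f\in H^1_G$, $M(f)=M_G$, and $E(f)\leq0$, then an $L^2$-preserving dilation of $f$ solves \eqref{ell}.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $f\neq0$ and $E(f)\leq0$, then $E((1+\eps)f)<0$ for $\eps>0$. A radial cutoff at a large radius keeps the energy negative.

(2) Let $f\in H^1_{G_x}$ have compact support and negative energy. For large $\kappa$, the terms of $\sum_{\sigma\in G/G_x}\sigma[f(\cdot-\kappa x)]$ have disjoint supports. The sum is $G$-invariant, has negative energy, and has mass $\#(Gx)M(f)$. Now apply (1) to $G_x$. The last claim follows because $E(\psi)=0$ for every solution of \eqref{ell}, by the Pohozaev identity.

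(3) By \eqref{GN}, we have $E(f)=0$, and $f$ maximizes
\[
\|f\|_{L^q}^q\,M(f)^{-2/d}\,\|\nabla f\|_{L^2}^{-2}
\]
on $H^1_G\setminus\{0\}$. Thus $-\Delta f+\omega f-F(f)$ annihilates $H^1_G$, where $\omega:=2\|\nabla f\|_{L^2}^2/(dM(f))>0$. This element of $H^{-1}$ is $G$-invariant. Averaging test functions over $G$ shows that it is zero, and a dilation changes $\omega$ to $1$.
\end{proof}

The next lemma is a symmetric version of Merle's construction \cite{M90}. We use the large-speed contraction argument of Le Coz, Li, and Tsai \cite{LLT}.

\begin{lemma}\label{multi}
Given a $G$-cluster $(x,\psi)$, there is a $G$-invariant solution of mass $\#(Gx)M(\psi)$ that exists for all large times and does not scatter. There is also one of the same mass that blows up in finite time.
\end{lemma}

\begin{proof}
For $\kappa\geq1$ and $\sigma\in G/G_x$, define
\[
Z_\sigma(t):=\sigma\big[e^{i(t+\kappa x\cdot y-\kappa^2|x|^2t)}\psi(y-2\kappa tx)\big],\qquad Z:=\sum_\sigma Z_\sigma,
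\]
where $y$ is the space variable. Each $Z_\sigma$ is a solution, and $Z$ is $G$-invariant. The error $e:=F(Z)-\sum_\sigma F(Z_\sigma)$ satisfies $|e|\leq C\sum_{\sigma\neq\sigma'}|Z_\sigma|^{4/d}|Z_{\sigma'}|$. Since $\psi$ decays exponentially \cite[Theorem 8.1.1]{Caz}, we have, for $t\geq0$ and any interval $J$,
\[
\|e\|_{L^{q'}([t,\infty)\times\R^d)}\leq Ce^{-c\kappa t},\qquad \|Z\|_{L^q(J\times\R^d)}\leq C|J|^{1/q},
\]
with $c,C>0$ independent of $\kappa$. Consider the map
\[
\Psi(w)(t):=-i\int_t^\infty e^{i(t-s)\Delta}\big(F(Z+w)-F(Z)+e\big)(s)\,ds
\]
on the $G$-invariant functions in the unit ball of the norm
\[
\|w\|_X:=\sup_{n\geq n_0}2^n\|w\|_{L^q([n\tau,\infty)\times\R^d)} .
\]
We apply the Strichartz estimate, use H\"older's inequality on each interval $[n\tau,(n+1)\tau]$, and sum a geometric series. This gives
\[
\|\Psi(w)-\Psi(w')\|_X\leq C(\tau^{1/q}+2^{-n_0})^{4/d}\|w-w'\|_X .
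\]
Fix $\tau$ small, and then $\kappa$ with $e^{-c\kappa\tau}\leq1/4$. Then $\|\Psi(0)\|_X\leq C2^{-n_0}$, so $\Psi$ is a contraction of the ball for large $n_0$. The same estimates give $\|w(t)\|_{L^2}\to0$ for its fixed point.

Therefore $u:=Z+w$ is a $G$-invariant solution of mass $\#(Gx)M(\psi)$ with $S_{[n_0\tau,\infty)}(u)=\infty$. Its pseudo-conformal image
\[
(-t)^{-d/2}e^{i|y|^2/4t}u(-1/t,-y/t),\qquad t\uparrow0,
\]
is $G$-invariant and has the same mass and the same Strichartz norm. It therefore blows up at $t=0$.
\end{proof}

\section{Preliminaries for the Scattering Result}\label{sec3}

We use the small data theory and the stability lemma for \eqref{NLS} freely (see \cite{TVZ,KV}). If $g\in\Gamma$ has scale parameter $\lambda$, then
\[
g[t]:=e^{it\Delta}\,g\,e^{-i\lambda^{-2}t\Delta}
\]
belongs to $\Gamma$ and has the same scale parameter. Moreover, $g[t]U(\lambda^{-2}t)$ is a solution whenever $U$ is. A sequence in $\Gamma$ either tends weakly to zero or has a strongly convergent subsequence with limit in $\Gamma$.

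\begin{proposition}[Profile decomposition]\label{PD}
Let $v_n$ be solutions of bounded mass, defined at time $0$. After passing to a subsequence, there are $\phi^j\in L^2$ and $h_n^j=g_n^je^{it_n^j\Delta}$, where $g_n^j\in\Gamma$ has scale parameter $\lambda_n^j$ and either $t_n^j\equiv0$ or $t_n^j\to\pm\infty$, with the following properties.
\begin{enumerate}
\item We have $(h_n^j)^{-1}h_n^l\wto0$ for $j\neq l$. The remainders $w_n^J:=v_n(0)-\sum_{j\leq J}h_n^j\phi^j$ satisfy $(h_n^j)^{-1}w_n^J\wto0$ for $j\leq J$, and $\sum_jM(\phi^j)\leq\liminf_n M(v_n)$.
\item Let $U^j$ be the maximal solution with $\|U^j(t_n^j)-e^{it_n^j\Delta}\phi^j\|_{L^2}\to0$. Let $\tau_n\geq0$ satisfy
\[
\limsup_{n\to\infty}\big(t_n^j+(\lambda_n^j)^{-2}\tau_n\big)<T_+(U^j)
\]
for every $j$ such that $U^j$ does not scatter forward. Then $v_n$ extends to $[0,\tau_n]$ for large $n$, we have $\limsup_nS_{[0,\tau_n]}(v_n)<\infty$, and
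\[
v_n(t)=\sum_{j\leq J}g_n^j[t]\,U^j\big(t_n^j+(\lambda_n^j)^{-2}t\big)+e^{it\Delta}w_n^J+r_n^J(t),
\]
where $\lim_{J\to\infty}\limsup_{n\to\infty}\sup_{t\in[0,\tau_n]}\|r_n^J(t)\|_{L^2}=0$.
\end{enumerate}
\end{proposition}

See \cite{MV,CK,BV} for (1), and \cite{Ker}, \cite{TVZ}, and \cite[Section 2]{Fan} for (2).

We call a solution $U$ on $[0,T_+)$ \emph{almost periodic} if it does not scatter forward and there is a compact set $K\subset L^2$ such that
\begin{equation}\label{AP}
g(t)^{-1}U(t)\in K,\qquad g(t)=g_{0,\,1/N(t),\,x(t),\,\xi(t)},\qquad t\in[0,T_+).
\end{equation}
We may assume that all elements of $K$ have mass $M(U)$. Condition \eqref{AP} holds if every sequence $U(t_n)$ has a subsequence that converges modulo $\Gamma$ \cite{TVZ}. The function $N$ is unique up to bounded factors. One can choose $N$ and $\xi$ locally Lipschitz with
\begin{equation}\label{par}
|N'|+|\xi'|\leq C_0N^3,
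\end{equation}
and for every non-endpoint admissible pair $(\alpha,r)$,
\begin{equation}\label{loc}
\|U\|_{L^\alpha(J;L^r)}\leq C\quad\text{whenever }\int_JN^2\,dt\leq1 .
\end{equation}
See \cite[Section 5]{KV} and \cite[Section 2]{D15}. In particular, $\int_0^{T_+}N^2\,dt=\infty$.

We next recall the frequency-localized interaction Morawetz identity. Let $\mathcal P$ be a smooth Littlewood--Paley projection to low frequencies, with symbol between $0$ and $1$. Put
\[
v:=\mathcal PU,\qquad \rho:=|v|^2,\qquad p:=\im(\overline v\nabla v).
\]
Let $a(t,x)$ be a bounded vector field, odd and smooth in $x$, whose derivative $\nabla a$ is a symmetric matrix. Define
\[
\cM(t):=\iint \rho(y)\,a(t,x-y)\cdot p(x)\,dx\,dy .
\]
Apart from terms containing $\mathcal PF(U)-F(v)$, we have $\partial_t\rho+2\dv p=0$ and
\[
\partial_tp_j+\sum_k\partial_k\Big(2\re(\partial_j\overline v\,\partial_kv)-\delta_{jk}\Big(\frac12\Delta\rho+\frac2{d+2}|v|^q\Big)\Big)=0 .
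\]
Let $\cE(t)$ be the total contribution of those terms to $\cM'(t)$. Integrating by parts and symmetrizing in $x$ and $y$, we obtain
\begin{equation}\label{Mor}
\begin{split}
\cM'-\cE={}&\iint\Big(\sum_{j,k}\partial_ka_j\,B_{jk}+\frac12\,\partial_ta\cdot Y\Big)\\
&-\iint\Big(\frac2{d+2}\dv a\,|v(x)|^q+\frac12\Delta\dv a\,\rho(x)\Big)\rho(y).
\end{split}
\end{equation}
Here $a$ is evaluated at $x-y$, we have set $Y:=\rho(y)p(x)-\rho(x)p(y)$, and $B$ is the symmetric matrix with
\[
e\cdot Be=\rho(y)|e\cdot\nabla v(x)|^2+\rho(x)|e\cdot\nabla v(y)|^2-2\,(e\cdot p(x))(e\cdot p(y))
\]
for $e\in\R^d$. From $(e\cdot p)^2\leq\rho\,|e\cdot\nabla v|^2$ we get the pointwise inequalities
\begin{equation}\label{B}
B\geq0,\qquad |Y|^2\leq\rho(x)\rho(y)\tr B .
\end{equation}

\begin{theorem}[Dodson {\cite[Theorems 1.9 and 1.10]{D15}}]\label{LTS}
Let $U$ be almost periodic on $[0,\infty)$ with $N\leq N(0)=1$ and $x(0)=\xi(0)=0$. Put $\Lambda(T):=\int_0^TN^3\,dt$.
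\begin{enumerate}
\item If $\Lambda(\infty)<\infty$, then $U\in L^\infty([0,\infty);H^s)$ for some $s>1$.
\item Let $\Lambda(\infty)=\infty$, and let $\mathcal P=P_{\leq C_1\Lambda(T)}$ with $C_1$ a large fixed constant. Suppose that $|a|\leq C$ and $|\nabla a|\leq C/|x|$, and also that $\|\partial_ta(t)\|_{L^1}\leq C$ if $d=2$. Then $\int_0^T\cE\,dt=o(\Lambda(T))$ as $T\to\infty$.
\end{enumerate}
\end{theorem}

\begin{remark}
In \cite{D15} these statements are worded for the minimal mass blow-up solution. They follow from the long time Strichartz estimates for almost periodic solutions in \cite{D12,D16a,D16b}, and their proofs use neither minimality nor a bound on the mass by $M(Q)$. They are applied to almost periodic solutions of mass larger than $M(Q)$ in \cite{Fan,D21}.
\end{remark}

\section{Proof of the Scattering Result}\label{sec4}

\subsection{Weak limits of invariant functions}

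\begin{proposition}\label{copies}
Let $f_n$ be bounded in $L^2_G$, and let $g_n\in\Gamma$. Suppose that $g_n^{-1}f_n\wto\phi$, where $\phi\in H^1\setminus\{0\}$ and $E(\phi)\leq0$. After passing to a subsequence, there are a point $x$ with finite orbit, a sequence $\tilde g_n$ adapted to $x$, and $\psi\in H^1_{G_x}\setminus\{0\}$ with $E(\psi)\leq0$ such that
\begin{equation}\label{pyth}
M\Big(f_n-\sum_{\sigma\in G/G_x}\sigma\tilde g_n\psi\Big)=M(f_n)-\#(Gx)M(\psi)+o(1).
\end{equation}
\end{proposition}

\begin{proof}
For $z=(y_0,\eta)\in\R^d\times\R^d$, let $W(z)f(y):=e^{i\eta\cdot y}f(y-y_0)$. Then $W(z)W(z')$ equals $W(z+z')$ up to a phase, and $W(z)\wto0$ as $|z|\to\infty$. With $G$ acting on both components of $z$, we have $\sigma W(z)=W(\sigma z)\sigma$. Write $g_n=e^{i\theta_n}D_nW(z_n)$, where the dilation $D_n$ commutes with $G$.

Suppose that $\sigma_1,\dots,\sigma_k\in G$ satisfy $|\sigma_jz_n-\sigma_lz_n|\to\infty$ for $j\neq l$. Then the functions $\sigma_jg_n\phi$ are asymptotically orthogonal. Since $f_n$ is invariant, we also have $(f_n,\sigma_jg_n\phi)_{L^2}\to M(\phi)$. Hence
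\begin{equation}\label{bessel}
M\Big(f_n-\sum_{j=1}^k\sigma_jg_n\phi\Big)=M(f_n)-kM(\phi)+o(1).
\end{equation}
In particular, $k\leq\sup_nM(f_n)/M(\phi)$.

\emph{Step 1: the identity component.} Let $G^0$ be the identity component of $G$. It is a normal subgroup of finite index. Let $z_n'$ be the component of $z_n$ orthogonal to the space of vectors fixed by $G^0$. We claim that $z_n'$ is bounded. Otherwise $|z_n'|\to\infty$ and $z_n'/|z_n'|\to\omega$ along a subsequence. The orbit $G^0\omega$ is connected and is not a point, so it is infinite. Elements $\sigma_j\in G^0$ with distinct $\sigma_j\omega$ then give \eqref{bessel} for arbitrarily large $k$, which is impossible.

\emph{Step 2: the stabilizer.} By Step 1, up to a uniformly bounded error, $\sigma z_n-z_n$ depends only on the coset $\sigma G^0$. We pass to a subsequence along which, for each $\sigma$, the quantity $|\sigma z_n-z_n|$ is bounded or tends to infinity. The elements of the first kind form a subgroup $H\supset G^0$, by the triangle inequality, and the bound is uniform on $H$. Therefore the average $\tilde z_n:=\int_H\sigma z_n\,d\sigma$ is fixed by $H$, and $z_n-\tilde z_n$ is bounded.

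Let $V\subset\R^d$ be the space of points fixed by $H$. An element $\sigma\notin H$ moves $\tilde z_n\in V\times V$ for large $n$. It therefore fixes only a proper subspace of $V$, which depends only on $\sigma H$. Choose $x\in V$ outside these finitely many subspaces. Then $G_x=H$, the orbit $Gx$ is finite, and $\tilde g_n:=D_nW(\tilde z_n)$ is adapted to $x$.

\emph{Step 3: the profile.} Along a subsequence, $\tilde g_n^{-1}f_n\wto\psi:=cW(z)\phi$ for some $z$ and some $c\in U(1)$. Since $\tilde g_n$ commutes with $H$, we have $\psi\in H^1_H$. Applying \eqref{bessel} to $\tilde g_n$, $\psi$, and a system of coset representatives gives \eqref{pyth}.

The function $\eta\mapsto E(W(0,\eta)\psi)$ takes the value $E(\phi)\leq0$. Its minimum is attained at $\eta=-P(\psi)/M(\psi)$. This vector is fixed by $H$, because $P(\sigma\psi)=\sigma P(\psi)$. Replacing $\psi$ by $W(0,\eta)\psi$ and $\tilde g_n$ by $\tilde g_nW(0,-\eta)$, we obtain $E(\psi)\leq0$ and keep the other properties.
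\end{proof}

\subsection{Construction of a critical element}
No symmetry is assumed in this subsection or in Propositions \ref{rigid} and \ref{limit} below. Let $u_n$ be solutions on compact intervals $I_n$ such that
\begin{equation}\label{H}
\sup_nM(u_n)<\infty,\qquad S_{I_n}(u_n)\to\infty .
\end{equation}
Let $\Omega[u_n]$ be the set of all weak subsequential limits of sequences $g_n^{-1}u_n(t_n)$ with $g_n\in\Gamma$ and $t_n\in I_n$. This set is bounded and $\Gamma$-invariant. It is weakly closed by a diagonal argument, since the weak topology is metrizable on bounded sets.

Different profiles evolve on different time scales, so we have to select one that develops a large norm first. The pigeonhole argument below is taken from \cite{KV10,DKM}.

\begin{lemma}\label{first}
Let $v_n$ satisfy \eqref{H} on intervals $[0,T_n]$, and decompose $v_n(0)$ as in Proposition \ref{PD}. Then there is $j$ such that $U^j$ does not scatter forward and $U^j(t)\in\Omega[v_n]$ for all $t$ in some interval $[t_*,T_+(U^j))$.
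\end{lemma}

\begin{proof}
Let $\mathcal J$ be the set of $j$ for which $U^j$ does not scatter forward. It is finite by the small data theory. It is nonempty, since otherwise Proposition \ref{PD} (2) would apply with $\tau_n=T_n$. For $j\in\mathcal J$, we have $t_n^j\equiv0$ or $t_n^j\to-\infty$. Choose times $b_k^j\uparrow T_+(U^j)$ in the lifespan of $U^j$ with $b_1^j>\lim_nt_n^j$, and put
\[
\tau_{n,k}:=\min_{j\in\mathcal J}\,(\lambda_n^j)^2(b_k^j-t_n^j).
\]
For each $k$, some index attains this minimum for infinitely many $n$. We fix an index $j$ that does so for infinitely many $k$.

Take such a $k$ and the corresponding subsequence of $n$. Proposition \ref{PD} (2) applies on $[0,\tau_{n,k}]$, and hence $\tau_{n,k}<T_n$ for large $n$. Given $t\in[b_1^j,b_k^j]$, put $s_n:=(\lambda_n^j)^2(t-t_n^j)\in[0,\tau_{n,k}]$ and $s_n^l:=t_n^l+(\lambda_n^l)^{-2}s_n$. We have
\[
g_n^j[s_n]^{-1}=e^{it\Delta}(h_n^j)^{-1}e^{-is_n\Delta}.
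\]
Therefore, for $J\geq j$,
\begin{align*}
g_n^j[s_n]^{-1}v_n(s_n)={}&U^j(t)+e^{it\Delta}\sum_{l\leq J,\ l\neq j}(h_n^j)^{-1}h_n^l\,e^{-is_n^l\Delta}U^l(s_n^l)\\
&+e^{it\Delta}(h_n^j)^{-1}w_n^J+g_n^j[s_n]^{-1}r_n^J(s_n).
\end{align*}
For each $l$, the times $s_n^l$ stay in an interval on which $U^l$ has finite Strichartz norm. Hence $e^{-is_n^l\Delta}U^l(s_n^l)$ is precompact in $L^2$. By Proposition \ref{PD} (1), the second and third terms tend weakly to zero. Letting $n\to\infty$ and then $J\to\infty$, we conclude that $U^j(t)\in\Omega[v_n]$. Since $k$ can be arbitrarily large, the lemma holds with $t_*=b_1^j$.
\end{proof}

\begin{proposition}\label{crit}
Under \eqref{H}, there is an almost periodic solution $U$ such that $U(t)\in\Omega:=\Omega[u_n]$ for all $t\in[0,T_+)$.
\end{proposition}

\begin{proof}
Let $\cA$ be the set of solutions that do not scatter forward and take values in $\Omega$ on $[0,T_+)$. It is nonempty by Lemma \ref{first} and time translation. By the small data theory, $m_c:=\inf_{\cA}M$ is positive.

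Let $v_n\in\cA$ satisfy $M(v_n)\to m_c$, and restrict $v_n$ to intervals $[0,T_n]$ on which \eqref{H} holds. Since $\Omega$ is $\Gamma$-invariant and weakly closed, we have $\Omega[v_n]\subset\Omega$. By Lemma \ref{first}, a time translate of some $U^j$ belongs to $\cA$. Thus $M(\phi^j)\geq m_c$. Since $(h_n^j)^{-1}v_n(0)\wto\phi^j$, it follows that
\begin{equation}\label{PS}
M(\phi^j)=m_c,\qquad \|v_n(0)-g_n^je^{it_n^j\Delta}\phi^j\|_{L^2}\to0 .
\end{equation}
In particular, there is $U\in\cA$ of mass $m_c$.

Now let $t_n\to T_+(U)$, and apply \eqref{PS} to $v_n=U(t_n+\cdot)$. The case $t_n^j\to+\infty$ does not occur, because $U^j$ does not scatter forward. If $t_n^j\to-\infty$, then $S_{(-\infty,0]}(e^{it\Delta}U(t_n))\to0$. The small data theory would give $S_{[0,t_n]}(U)\to0$, which is false. Hence $t_n^j\equiv0$, and a subsequence of $U(t_n)$ converges modulo $\Gamma$. This proves that $U$ is almost periodic.
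\end{proof}

\subsection{Rigidity}

\begin{proposition}\label{rigid}
Let $U$ be almost periodic, of any mass $m$, and let $K$ be as in \eqref{AP}. Then $\Gamma K$ contains a function $\phi\in H^1$ with $E(\phi)\leq0$.
\end{proposition}

\begin{proof}
\emph{Step 1: normalization.} Suppose first that $N$ is unbounded. Choose $t_n\to T_+$ with $N_n:=N(t_n)=\max_{[0,t_n]}N$ and $g(t_n)^{-1}U(t_n)\to V_0\in K$. Let $V_n$ and $V$ be the solutions with data $g(t_n)^{-1}U(t_n)$ and $V_0$. Since $S_{[0,t_n]}(U)\to\infty$, the stability lemma shows that $V$ does not scatter backward.

Fix $t\leq0$ in the lifespan of $V$. For large $n$, we have $V_n(t)\in\gamma_nK$, where $\gamma_n\in\Gamma$ has scale parameter $N_n/N(t_n+N_n^{-2}t)\geq1$. Since $V_n(t)\to V(t)\neq0$, a subsequence of $\gamma_n$ converges. Thus $\overline{V(-t)}$ is almost periodic, with compact set $\{\overline f:f\in K\}$ up to phases and with bounded $N$. The conclusion is invariant under complex conjugation, so we may assume from the start that $N$ is bounded.

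Then $T_+=\infty$, because $\int_0^{T_+}N^2dt=\infty$. We apply a fixed symmetry and replace $N$ by $\min\{N,N(0)\}$. This replaces $K$ by another compact subset of $\Gamma K$ and gives the normalization of Theorem \ref{LTS}.

\emph{Step 2: the case $\Lambda(\infty)<\infty$.} By \eqref{par}, we have $N(t)\to0$ and $\xi(t)\to\xi_\infty$. Hence the Fourier transform of $U(t)$ concentrates at $\xi_\infty$. Together with Theorem \ref{LTS} (1), this gives $\|(\nabla-i\xi_\infty)U(t)\|_{L^2}\to0$. The quantity
\[
E(e^{-i\xi_\infty\cdot x}U(t))=E(U)-\xi_\infty\cdot P(U)+\tfrac12|\xi_\infty|^2m
\]
is constant in time, so it is at most zero. We take $\phi=e^{-i\xi_\infty\cdot x}U(0)$.

\emph{Step 3: the weight.} Suppose now that $\Lambda(\infty)=\infty$ and that the conclusion fails. Let $\eps\in(0,1)$ be given by Lemma \ref{coer}. Let $R,L\geq1$ be parameters, and let $\tN$ be given by Lemma \ref{slow}. Constants denoted by $C$ do not depend on $R$, $L$, or $T$.

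Take a smooth nonincreasing function $\varphi$ with $\varphi=1$ on $[0,1]$ and $\varphi=0$ on $[2,\infty)$. Define
\[
b(z):=\frac z{|z|}\int_0^{|z|}\varphi(s)\,ds,\qquad a(t,x):=R\,b\Big(\frac{\tN(t)x}R\Big),\qquad \varphi_t(x):=\varphi\Big(\frac{\tN(t)|x|}R\Big).
\]
The matrix $\nabla b$ has radial eigenvalue $\varphi(|z|)$ and tangential eigenvalue $|z|^{-1}\int_0^{|z|}\varphi$. Therefore
\[
\tN\varphi_t\,\mathrm{Id}\leq\nabla a\leq\tN\,\mathrm{Id},\qquad |\Delta\dv a|\leq CR^{-2}\tN^3,\qquad \partial_ta=\tN'\varphi_t\,x .
\]
Moreover, $|a|\leq2R$ and $|\nabla a|\leq CR/|x|$. If $d=2$, then $\|\partial_ta\|_{L^1}\leq CR^3|\tN'|\tN^{-3}\leq CR^3$. Thus Theorem \ref{LTS} (2) applies.

We take $C_1\geq2C_0$ there, and write $\Lambda=\Lambda(T)$. On $[0,T]$ we have $|\xi|\leq C_0\Lambda$ and $N\leq1$. By the compactness of $K$,
\begin{equation}\label{trunc}
\sup_{[0,T]}\|U-v\|_{L^2}=o(1),\qquad \sup_{[0,T]}\|(\nabla-i\xi(t))v\|_{L^2}=o(\Lambda)
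\end{equation}
as $T\to\infty$. Since $a$ is odd, $\cM$ does not change when $p$ is replaced by $p-\xi(t)\rho$. Hence $\sup_{[0,T]}|\cM|=o(\Lambda)$ for fixed $R$.

\emph{Step 4: a lower bound for $\cM'$.} We use \eqref{B}, the bound $|x-y|\leq2R/\tN$ on the support of $\varphi_t(x-y)$, and $|\tN'|\leq C_0\tN^3$. They give
\[
\frac12\Big|\iint\partial_ta\cdot Y\Big|\leq\eps\tN\iint\varphi_t\tr B+C\eps^{-1}R^2|\tN'| .
\]
Since $B\geq0$, $M(v)\leq m$, and $2d/(d+2)=4/q$, the identity \eqref{Mor} yields
\begin{equation}\label{low}
\cM'-\cE\geq\tN\Big((1-\eps)\iint\varphi_t\tr B-\frac{4m}q\|v\|_{L^q}^q-\frac{CN^2}{R^2}\Big)-\frac{CR^2}\eps|\tN'| .
\end{equation}

Let $0\leq\chi_0\leq1$ be smooth, equal to $1$ for $|z|\leq1/4$, and equal to $0$ for $|z|\geq1/2$. Put
\[
\chi:=\chi_0\big(N(t)(x-x(t))/R\big),\qquad f:=\chi v .
\]
Since $\tN\leq N$, we have $\varphi_t(x-y)\geq\chi(x)^2\chi(y)^2$. With $D$ as in Lemma \ref{coer}, it follows that
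\[
\iint\varphi_t\tr B\geq2M(f)\int\chi^2|\nabla v|^2-2|P(f)|^2\geq2D(f)-CR^{-2}N^2 .
\]
Here we used $\int\chi^2|\nabla v|^2=\|\nabla f\|_{L^2}^2+\int\chi\Delta\chi\,\rho$. Next, set
\[
\delta:=\sup_{t\in[0,T]}\|v(t)\|_{L^2(|x-x(t)|\geq R/4N(t))}.
\]
By compactness and \eqref{trunc}, $\delta$ is as small as we wish when $R$ and $T$ are large. In particular, $g(t)^{-1}f$ is then within distance $\eps$ of $K$. Lemma \ref{coer} and scaling give
\[
(1-\eps)D(f)-\frac{2m}q\|f\|_{L^q}^q\geq\eps N^2 .
\]
Let $(\alpha,r)$ be the admissible pair with $\alpha=q-1/d$. H\"older's inequality on the set $\{\chi\neq1\}$ gives
\[
\|v\|_{L^q}^q\leq\|f\|_{L^q}^q+C\delta^{1/d}\|U\|_{L^r}^\alpha .
\]
Inserting these three estimates into \eqref{low}, we obtain
\begin{equation}\label{low2}
\cM'-\cE\geq(2\eps-CR^{-2})\tN N^2-C\delta^{1/d}\tN\|U\|_{L^r}^\alpha-C\eps^{-1}R^2|\tN'| .
\end{equation}

\emph{Step 5: conclusion.} Put $\tilde\Lambda:=\int_0^T\tN N^2dt$. On an interval $J$ with $\int_JN^2dt=1$, the function $\tN$ varies by a factor of at most $e^{C_0}$. Hence \eqref{loc} gives
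\[
\int_0^T\tN\|U\|_{L^r}^\alpha\,dt\leq C(1+\tilde\Lambda).
\]
We integrate \eqref{low2} and use Lemma \ref{slow}. For fixed $R$ and $L$, the result is
\[
\Big(2\eps-\frac C{R^2}-C\delta^{1/d}-\frac{CR^2}{\eps L}\Big)\tilde\Lambda\leq\frac{CR^2}\eps+o(\Lambda).
\]
Choose first $R$ and then $L$ so large that the bracket is at least $\eps$ for all large $T$. Since $\tilde\Lambda\geq e^{-C_0L}\Lambda$ and $\Lambda\to\infty$, we reach a contradiction.
\end{proof}

\begin{proposition}\label{limit}
Under \eqref{H}, the set $\Omega[u_n]$ contains a function $\phi\in H^1\setminus\{0\}$ with $E(\phi)\leq0$.
\end{proposition}

\begin{proof}
Let $U$ be given by Proposition \ref{crit}, and take $K$ to be the closure of $\{g(t)^{-1}U(t)\}$. Then $\Gamma K\subset\Omega[u_n]\setminus\{0\}$, and Proposition \ref{rigid} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (1)]
Let $u_n$ be $G$-invariant solutions satisfying \eqref{H}. By Propositions \ref{limit} and \ref{copies}, there are a subsequence and times $t_n\in I_n$ such that \eqref{pyth} holds for $f_n=u_n(t_n)$. Since $\psi\in H^1_{G_x}\setminus\{0\}$ and $E(\psi)\leq0$, Lemma \ref{var} (2) gives, along this subsequence,
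\begin{equation}\label{chain}
\liminf_{n\to\infty}M(u_n)\geq\#(Gx)\,M(\psi)\geq\#(Gx)\,M_{G_x}\geq M_G .
\end{equation}
Consequently, for $m<M_G$, the quantity $S_I(u)$ is bounded uniformly over all $G$-invariant solutions of mass at most $m$ and all compact intervals $I$ in their lifespans. The local theory then gives global existence and scattering.
\end{proof}

\section{Proof of the Results at the Threshold}\label{sec5}

\begin{lemma}\label{eq}
Let $u_n$ be $G$-invariant solutions satisfying \eqref{H} and $M(u_n)\to M_G$. After passing to a subsequence, there are a $G$-cluster $(x,\psi)$ of mass $M_G$, times $t_n\in I_n$, and a sequence $g_n$ adapted to $x$ such that
\[
u_n(t_n)-\sum_{\sigma\in G/G_x}\sigma g_n\psi\to0\quad\text{in }L^2 .
\]
\end{lemma}

\begin{proof}
All inequalities in \eqref{chain} are equalities. Thus the right-hand side of \eqref{pyth} tends to zero, and $M(\psi)=M_{G_x}$. By Lemma \ref{var} (3) for the group $G_x$, a dilation of $\psi$ solves \eqref{ell}. We absorb this fixed dilation into $\tilde g_n$, which remains adapted to $x$.
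\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (2) and (3)]
By Lemma \ref{var} (1), there are compactly supported data in $H^1_G$ with negative energy and mass tending to $M_G$. By Glassey's virial argument \cite{Gla}, the corresponding solutions blow up in finite time. By persistence of regularity, their Strichartz norms are infinite. Lemma \ref{eq} therefore gives a $G$-cluster of mass $M_G$. Together with Lemmas \ref{var} (2) and \ref{multi}, this proves (2).

For (3), choose compact intervals $I_n\subset[0,T_+)$ with $\inf I_n\to T_+$ and $S_{I_n}(u)\to\infty$, and apply Lemma \ref{eq} with $u_n=u$.
\end{proof}

\appendix

\section{Lemmas}\label{appA}

\begin{lemma}\label{coer}
Let $K\subset L^2$ be a compact set of functions of mass $m>0$. Suppose that $\Gamma K$ contains no $H^1$ function of nonpositive energy. Put $D(f):=M(f)\|\nabla f\|_{L^2}^2-|P(f)|^2$. Then there is $\eps\in(0,1)$ such that
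\[
(1-\eps)D(f)-\frac{2m}q\|f\|_{L^q}^q\geq\eps
\]
for every $f\in H^1$ whose $L^2$ distance from $K$ is at most $\eps$.
\end{lemma}

\begin{proof}
Otherwise the inequality fails for some $\eps_n\to0$ and $f_n\in H^1$ with $f_n\to\phi\in K$ in $L^2$. Put $\xi_n:=P(f_n)/M(f_n)$ and $h_n:=e^{-i\xi_n\cdot x}f_n$. Then $D(f_n)=M(f_n)\|\nabla h_n\|_{L^2}^2$, so
\begin{equation}\label{A1}
(1+o(1))\|\nabla h_n\|_{L^2}^2\leq\frac2q\|h_n\|_{L^q}^q+o(1).
\end{equation}
For $\mu>0$, write $|h_n|=(|h_n|-\mu)_++\min\{|h_n|,\mu\}$. Since $|h_n|$ converges in $L^2$, the mass of the first term tends to zero as $\mu\to\infty$, uniformly in $n$. For large $\mu$, the Gagliardo--Nirenberg inequality gives
\[
\|h_n\|_{L^q}^q\leq\tfrac12\|\nabla h_n\|_{L^2}^2+C_\mu .
\]
By \eqref{A1}, $h_n$ is bounded in $H^1$. This forces $\xi_n$ to be bounded, because $\widehat{f_n}$ converges to a nonzero limit in $L^2$. Along a subsequence, $h_n$ converges to $h=e^{-i\xi\cdot x}\phi\in\Gamma K$ strongly in $L^2$ and weakly in $H^1$, and hence strongly in $L^q$. Then \eqref{A1} gives $E(h)\leq0$, a contradiction.
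\end{proof}

The next lemma is a closed-form version of the procedure by which peaks of $N$ are removed in \cite{D15}.

\begin{lemma}\label{slow}
Let $0<N\leq1$ be locally Lipschitz on $[0,\infty)$, with $|N'|\leq C_0N^3$ and $\int_0^\infty N^2dt=\infty$. For every $L\geq1$ there is a locally Lipschitz function $\tN$ such that $e^{-C_0L}N\leq\tN\leq N$, $|\tN'|\leq C_0\tN^3$ almost everywhere, and
\[
\int_0^T|\tN'|\,dt\leq2+\frac2L\int_0^T\tN N^2\,dt\quad\text{for all }T>0 .
\]
\end{lemma}

\begin{proof}
Use the variable $\tau=\int_0^tN^2$. Put $\nu(\tau):=N(t)$, and $\nu(\tau):=N(0)$ for $\tau<0$. Then $\log\nu$ is $C_0$-Lipschitz. Define $\tN(t):=\tilde\nu(\tau)$, where
\[
\tilde\nu(\tau):=\max\big\{\min\nolimits_J\nu:\ J\ni\tau\text{ is a closed interval of length }L\big\}.
\]
Then $e^{-C_0L}\nu\leq\tilde\nu\leq\nu$, and $\log\tilde\nu$ is $C_0$-Lipschitz.

Suppose that $c:=\tilde\nu(\tau)<\nu(\tau)$. Then $\nu\geq c$ on an interval of length at least $L$ that contains $\tau$ in its interior. Hence $\tau$ is a local minimum of $\tilde\nu$. It follows that, at almost every point, $\tilde\nu'=0$ or $\tilde\nu=\nu$. This gives $|\tN'|=N^2|\tilde\nu'|\leq C_0\tN^3$.

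Finally, every component of $\{\tilde\nu>c\}$ has length at least $L$. The number of boundary points of this set in $(0,\tau)$ is therefore at most
\[
2+\frac2L\,\big|\{\tilde\nu>c\}\cap(0,\tau)\big| .
\]
We integrate over $c\in(0,1)$ and use the coarea formula.
\end{proof}

\section{Applications}\label{appB}

We use the following fact: an $H^1$ function with mass $M(Q)$ and nonpositive energy equals $Q$ up to a constant phase, a translation, and a dilation \cite{W,Kw}.

\medskip
\noindent\underline{Nontrivial phases.}
If $c=1$ for all $(c,A)\in G$, then $Q\in H^1_G$ and $M_G=M(Q)$. Conversely, let $M_G=M(Q)$. A $G$-cluster $(x,\psi)$ of this mass has $G_x=G$ and $M(\psi)=M(Q)$. Thus $\psi$ is $G$-invariant and has constant phase, which forces $c=1$ for all $(c,A)\in G$.

\medskip
\noindent\underline{Reflection groups.}
Let $W\subset O(d)$ be a finite group generated by reflections, and let $G=\{(\det A,A):A\in W\}$. Then
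\[
M_G=\#W\cdot M(Q).
\]
Indeed, a function $f\in H^1_G$ has zero trace on the mirrors. Its restriction to a chamber, extended by zero, lies in $H^1$ and has mass $M(f)/\#W$ and energy $E(f)/\#W$. This gives the lower bound. The upper bound is Lemma \ref{var} (2) for a point $x$ inside a chamber.

Let $(x,\psi)$ be a cluster of mass $M_G$. The group $G_x$ is again generated by reflections. The restriction of $\psi$ to one of its chambers, extended by zero, has mass $M(Q)$ and zero energy, so it vanishes nowhere. Hence $G_x$ is trivial, and we can take $\psi=Q$ in Theorem \ref{main} (3).

For example, odd solutions of the quintic equation on the line scatter if their mass is less than $2M(Q)=\sqrt3\,\pi$. At this mass, they either scatter or approach a soliton--antisoliton pair along a sequence of times. For functions that are antisymmetric in the $d$ coordinates, the threshold is $d!\,M(Q)$.

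\medskip
\noindent\underline{Sign symmetries in the plane.}
Let $d=2$ and $G\subset\{\pm1\}\times O(2)$. Since $L^2_G\neq\{0\}$, the group $G$ is the graph of a character of a closed subgroup of $O(2)$. Suppose that the character is nontrivial. Then the subgroup is finite, because radial functions are even under every reflection. Let $n$ be the number of its rotations. If the character is trivial on the rotations, the previous example gives $M_G=2nM(Q)$. Otherwise,
\[
M_G=nM(Q).
\]

For the upper bound, we use Lemma \ref{var} (2). We take any $x\neq0$ if the group is cyclic. If it is dihedral, we take $x\neq0$ on a mirror whose reflection has sign $+1$.

For the lower bound, let $h\in H^1_G$ be real, smooth, and compactly supported. It vanishes at the origin and changes sign under the rotation by $2\pi/n$. We claim that the rotations permute the components of $\{h\neq0\}$ freely. A component fixed by a nontrivial rotation would contain a Jordan curve around the origin. Its image under the rotation by $2\pi/n$ would be a disjoint Jordan curve around the origin enclosing the same area, which is impossible.

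Restrict $h$ to one component from each orbit and apply Weinstein's inequality. This gives
\[
\|h\|_{L^4}^2\leq\Big(\frac2{nM(Q)}\Big)^{1/2}\|h\|_{L^2}\|\nabla h\|_{L^2}.
\]
The inequality extends to all $f\in H^1_G$ by density, the bound $\|f\|_{L^4}^2\leq\|\re f\|_{L^4}^2+\|\im f\|_{L^4}^2$, and the Cauchy--Schwarz inequality. Hence $M_G\geq nM(Q)$.

\medskip
\noindent\underline{Infinite groups.}
If $G$ is connected, every finite orbit is a point. The threshold is then the least mass of a $G$-invariant standing wave. This covers the axial vortices
\[
e^{i\ell\vartheta}w(r,x_3,\dots,x_d),\qquad x_1+ix_2=re^{i\vartheta},\quad \ell\in\mathbb Z,\quad d\geq3,
\]
for which the embedding $H^1_G\hookrightarrow L^q$ is not compact. If $w$ is also required to be odd in $x_d$, the threshold doubles. This follows from restriction to $\{x_d>0\}$ and Lemma \ref{var} (2).

\end{document}
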